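\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\m}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\cg}{cov.gon}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\Der}{Der}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{AD}[theorem]{Assumptions and Discussion}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cayley-Bacharach sets and irrationality]
{Cayley-Bacharach Sets of Small Degree,\\ and the Irrationality of Complete Intersections}
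\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14M10, 14E08; Secondary 13A30, 13C40, 13D40, 14N05}

\begin{abstract}
The core of a finite set of points records the degrees in which the set
satisfies the Cayley-Bacharach condition. We show that a set with few points
and a deep core lies on a variety of small degree. For arbitrary sets we prove
a conjecture of Levinson and Ullery and answer a question of Picoco. For Galois
orbits on a complete intersection we prove a converse of the Cayley-Bacharach
theorem. Our main application is that a very general complex complete
intersection of dimension $n$ and large degrees $d_1,\ldots,d_c$ has degree of
irrationality exactly $d_1\cdots d_c-m(n,c)$, where $m(n,c)$ does not depend on
the degrees. One has $m(n,c)=c(n+1)$ in codimensions two and three, and for
surfaces of any codimension $c\geq 2$.
\end{abstract}

\maketitle

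\section{Introduction}

This paper grew out of a question of Fouli, Polini, and Ulrich \cite{FPU}, who
ask what the core of the homogeneous maximal ideal says about the geometry of a
projective scheme. The {\it core} of an ideal is the intersection of its
reductions. Let $\Gamma\subset\PP^N$ be a finite set of points and $\m$ the
maximal ideal of its homogeneous coordinate ring. One says that $\Gamma$
satisfies the {\it Cayley-Bacharach condition} $\CB(r)$ if a form of degree $r$
that vanishes at all but one of the points vanishes at all of them. The
description of the core in \cite{FPU} shows that
\[
\Gamma \text{ satisfies } \CB(r) \quad\Longleftrightarrow\quad \core(\m)\subset \m^{r+2}.
\]
By the Cayley-Bacharach theorem, sets with few points and a deep core are
obtained by cutting a variety of small degree with hypersurfaces of large
degree. Our goal is to prove converses of this fact, and to use them to find the
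rational maps of least degree from a complete intersection to projective space.

We first treat arbitrary sets whose size is at most quadratic in $r$. If
$\Gamma$ satisfies $\CB(r)$ and has at most $(d+1)r+1$ points, then it lies on a
union of positive-dimensional linear spaces whose dimensions add up to at most
$d$ (see Theorem~\ref{LU}). This was conjectured by Levinson and Ullery
\cite[1.2]{LU}. They proved several cases, and Banerjee \cite{Ba} proved the case
$r\gg d$. If $\Gamma$ has fewer than $t(r+3-t)$ points, then it lies on a reduced
curve of degree less than $t$ (see Theorem~\ref{Pic}). This answers a question of
Picoco \cite{Pi}, who had settled the cases $t\leq5$; see \cite{EP} for the plane
and \cite{Ba} for an asymptotic result. Both proofs are short. They rest on a
linear version of Kneser's addition theorem and on Gotzmann's persistence
theorem, respectively.

The sets that arise in birational geometry are usually far larger, but they are
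permuted transitively by a monodromy group. Let $X\subset\PP^N$ be defined by
forms of large degrees $d_1\leq\dots\leq d_c$ over a field of characteristic
zero, and write
\[
n=N-c,\qquad D=d_1\cdots d_c,\qquad r=d_1+\dots+d_c-N-1 .
\]
Our main technical result concerns a Galois orbit $\Gamma\subset X$ that
satisfies $\CB(r)$ and has at most $BD$ points, where $B$ is a fixed integer. We
show that either $\Gamma$ lies on a positive-dimensional subvariety of $X$ whose
degree is much smaller than $|\Gamma|$, or else $\Gamma$ lies on a variety of
dimension $c$ and degree at most $B$ (see Theorem~\ref{main}). Here and below,
`large' means that $d_1$ exceeds a bound depending only on $N$ and $B$. The ratios
of the degrees are arbitrary.

Now let $X$ be a smooth complex complete intersection. Its {\it degree of
irrationality} $\irr(X)$ is the least degree of a dominant rational map
$X\dashrightarrow\PP^n$. Its {\it covering gonality} $\cg(X)\leq\irr(X)$ is the
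least gonality of a family of curves covering $X$. Bastianelli, De Poi, Ein,
Lazarsfeld, and Ullery \cite{BDELU}, building on \cite{BCD}, proved that a very
general hypersurface of degree $d\geq 2n+1$ has $\irr(X)=d-1$, and they asked
what happens for complete intersections. For curves the answer is due to
Lazarsfeld \cite{La1} and to Hotchkiss, Lau, and Ullery \cite{HLU}. In higher
dimension and for large degrees, the best result we know is that of Chen, Church,
and Zhao \cite{CCZ}: for every $\epsilon>0$, a general complete intersection of
sufficiently large degrees has $\cg(X)\geq(1-\epsilon)D$.

We prove that on {\it every} smooth complete intersection of large degrees, the
general fiber of a map $X\dashrightarrow\PP^n$ of degree at most $D$ lies in a
$c$-plane, and that $\cg(X)\geq\prod(d_i-n)$ (see Theorem~\ref{smooth}). For
general $X$ the difference $D-\cg(X)$ is bounded independently of the degrees
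(see Corollary~\ref{covgon}). For very general $X$ we describe all maps of degree
at most $D$ (see Theorem~\ref{cong}) and deduce the exact formula
\[
\irr(X)=d_1\cdots d_c-m(n,c),
\]
where $m(n,c)$ depends only on the dimension and the codimension (see
Theorem~\ref{constant}). If $c\geq2$ and either $n\leq 2$ or $c\leq3$, then
\[
\irr(X)=d_1\cdots d_c-c(n+1),
\]
and every map of least degree is a linear projection (see Theorem~\ref{value}).
Some restriction is needed here, for $m(n,c)>c(n+1)$ when $n\geq3$ and $c$ is
large (see Remark~\ref{osc}). We do not determine $m(n,c)$ when $n\geq 3$ and
$c\geq4$, and we make no attempt to optimize the bound on $d_1$.

The proof of Theorem~\ref{main} compares $\Gamma$ with the smallest complete
intersection of which it is an isolated part, much as the $\alpha$-invariant of
\cite[3.3]{FPU} compares a ring with a Gorenstein ring mapping onto it. The
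Cayley-Bacharach condition bounds the {\it sum} of the degrees of this complete
intersection from below (see Lemma~\ref{duality}). A converse of B\'ezout's
theorem, which goes back to Chardin and Philippon \cite{CP} and Walsh \cite{W},
bounds their {\it product} from above (see Proposition~\ref{bezout}). Together
the two bounds force $n$ of the degrees to be bounded, unless $X$ has a small
subvariety through $\Gamma$. A deformation argument then removes the constants
lost along the way (see Lemma~\ref{deform}). Lower bounds for Cayley-Bacharach
sets inside a zero-dimensional complete intersection also follow from the
Eisenbud-Green-Harris conjecture, for which a proof in characteristic zero has
recently been announced \cite{O}. We do not use that result.

\section{What does a deep core say about a set of points?}

We begin with the translation between cores and the Cayley-Bacharach condition.

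\begin{AD}\label{points}
Let $k$ be an infinite field, $S=k[x_0,\ldots,x_N]$, and $\Gamma\subset\PP^N_k$ a
nonempty finite set of rational points. Write $R=S/I_\Gamma$, with homogeneous
maximal ideal $\m$, and let $y$ be a linear form that is regular on $R$. A {\it
separator} is a form that vanishes at all points of $\Gamma$ except exactly one.
According to \cite[5.2 and 5.3]{FPU}, $\core(\m)$ is the product of $\m$ and the
ideal generated by the separators. Hence $\Gamma$ satisfies $\CB(r)$ if and only
if $\core(\m)\subset\m^{r+2}$. We assume that this holds for a given $r\geq1$.

Dividing by powers of $y$ we identify $R_1$ with a subspace $V$ of the algebra
$k^\Gamma$, and $R_j$ with the span $V^j$ of the $j$-fold products. Then $\CB(r)$
says that $V^r$ contains no function supported at exactly one point. For a
subspace $A\subset k^\Gamma$ write $\St(A)=\{x\in k^\Gamma\mid xA\subset A\}$.
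Mirandola and Z\'emor \cite{MZ} proved the following version of Kneser's theorem:
if $A$ and $A'$ are subspaces containing $1$, then
\begin{equation}\label{kneser}
\dim AA'\geq\dim A+\dim A'-\dim\St(AA').
\end{equation}
A closely related splitting theorem for tensors is proved in \cite{LP}.
\end{AD}

\begin{theorem}\label{LU}
In the setting of $\ref{points}$ there is a partition
$\Gamma=\Gamma_1\cup\dots\cup\Gamma_l$ into sets satisfying $\CB(r)$ such that the
linear span of $\Gamma_i$ has dimension $n_i\geq1$ and $|\Gamma_i|\geq rn_i+2$. In
particular, if $|\Gamma|\leq(d+1)r+1$, then $\sum n_i\leq d$.
\end{theorem}

\begin{proof}
The subalgebra $\St(V^r)$ of $k^\Gamma$ is spanned by the characteristic functions
of the parts $\Gamma_i$ of a partition. Let $V_i$ be the restriction of $V$ to
$\Gamma_i$. Then $V^r=\bigoplus V_i^r$ and $\St(V_i^r)=k$. Thus $\Gamma_i$
satisfies $\CB(r)$, which gives $n_i\geq1$ and $\dim V_i^r<|\Gamma_i|$. For
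$1\leq j\leq r$ one has $\St(V_i^j)\subset\St(V_i^r)=k$. Now (\ref{kneser}) shows
that $\dim V_i^j\geq\dim V_i^{j-1}+n_i$. Therefore
$|\Gamma_i|>\dim V_i^r\geq rn_i+1$.
\end{proof}

The next proof uses the analysis of maximal growth by Bigatti, Geramita, and
Migliore \cite{BGM}. We include the part of their argument that we need.

\begin{theorem}\label{Pic}
In the setting of $\ref{points}$ suppose that $|\Gamma|<t(r+3-t)$ for some integer
$t$. Then $\Gamma$ lies on a reduced curve of degree less than $t$.
\end{theorem}

\begin{proof}
Replacing $t$ by $r+3-t$ if necessary we may assume that $2t\leq r+3$. Let
$\Delta$ be the Hilbert function of $R/yR$. Its values add up to $|\Gamma|$, and
$\Delta(r+1)>0$ because $\dim R_r<|\Gamma|$. Since
\[
\sum_{j=0}^{r+1}\min\{j+1,\,t,\,r+2-j\}=t(r+3-t),
\]
there is a $j\leq r+1$ with $\Delta(j)\leq\min\{j,\,t-1,\,r+1-j\}$. By Macaulay's
theorem \cite[4.2.10]{BH}, $\Delta$ is nonincreasing from $j$ on. It cannot
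decrease strictly all the way to $r+1$. Hence for some $i\leq r$ we have
\[
\Delta(i)=\Delta(i+1)=\delta,\qquad 1\leq\delta\leq\min\{i,\,t-1\}.
\]

Let $J$ be the ideal generated by the forms of degree at most $i$ in $I_\Gamma$,
and $\overline J$ its image in $\overline S=S/yS$. The Hilbert function of
$\overline S/\overline J$ has maximal growth in degree $i$. By Gotzmann's
persistence theorem \cite[4.3.3]{BH} it equals $\delta$ in all degrees $\geq i$.
The corresponding lexsegment ideal is generated in degrees $\leq i$, so
$\overline J$ is $i$-regular \cite{Pa}. In particular, the relations modulo $y$
among the generators $F_l$ of $J$ are generated in degrees $\leq i+1$. Such a
relation gives an equation $\sum a_lF_l=yG$ with $G\in I_\Gamma$ of degree
$\leq i$, hence $G\in J$. Thus every relation lifts to $S$, which means that $y$
is regular on $S/J$.

It follows that $J$ is $i$-regular and defines a scheme $W\supset\Gamma$ of
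dimension one and degree $\delta$. As $r\geq i$, the map $S_r\to H^0(\cO_W(r))$ is
surjective. A point of $\Gamma$ isolated in $W$ would therefore have a separator
of degree $r$. So $\Gamma$ lies on the one-dimensional part of $W_{\rm red}$.
\end{proof}

Both bounds are sharp, as one sees from $(d+1)r+2$ points on a rational normal
curve of degree $d+1$, and from plane complete intersections of type $(t,r+3-t)$
with $2t\leq r+3$.

\section{Initial degrees of local equations}

To go beyond the quadratic range we need to control the degrees of the equations
that cut out a variety near its generic point.

\begin{AD}\label{local}
Let $K$ be a field of characteristic zero, $S=K[x_0,\ldots,x_N]$, and
$\PP=\PP^N_K$. A {\it variety} is an integral closed subscheme of $\PP$; it need
not be geometrically irreducible. We write $I_V$, $\cI_V$, $H_V$ for the ideal,
the ideal sheaf, and the Hilbert function of a subscheme $V$.

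We use B\'ezout's inequality in the following form. Let $T$ be a component of the
intersection of a variety $V$ with several hypersurfaces, and let $\rho$ be its
codimension in $V$. Then $\deg T/\deg V$ is at most the product of the degrees of
some $\rho$ of these hypersurfaces. To see this, intersect $V$ with one of the
hypersurfaces not containing it, pass to a component containing $T$, and repeat.

Let $V$ be a variety of codimension $s\geq 1$, and let $\mathfrak n$ be the maximal
ideal of the regular local ring $\cO_{\PP,V}$. For $1\leq i\leq s$ we set
\begin{align*}
\ve_i(V)&=\min\{t\mid [I_V]_t\text{ generates an ideal of height}\geq i\text{ in }\cO_{\PP,V}\},\\
\delta_i(V)&=\min\{t\mid [I_V]_t\text{ spans a subspace of dimension}\geq i\text{ in }\mathfrak n/\mathfrak n^2\}.
\end{align*}
Both sequences are nondecreasing and $\ve_i\leq\delta_i$. The ideal $I_V$ contains
forms of degrees $\ve_1,\ldots,\ve_s$ that are a regular sequence in
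$\cO_{\PP,V}$, and forms of degrees $\delta_1,\ldots,\delta_s$ that generate
$\mathfrak n$. Forms in $I_V$ are independent in $\mathfrak n/\mathfrak n^2$ if and
only if some maximal minor of their Jacobian matrix is not in $I_V$.
\end{AD}

Our first lemma is a Cayley-Bacharach theorem that allows excess components away
from $\Gamma$; compare \cite{CP, EL}.

\begin{lemma}\label{duality}
Let $g_1,\ldots,g_N\in S$ be forms of positive degrees with zero scheme $Z$, and
let $\Gamma\subset Z$ be a finite reduced subscheme whose points are isolated in
$Z$. Suppose that $H_\Gamma(r)<\deg\Gamma$, and set $u=\sum\deg g_i-N-1-r$. Then
$u\geq0$, and there is a form $h$ of degree $u$ such that
$h\,\cI_\Gamma\subset\cI_Z$ and $h\notin\cI_{Z,p}$ for some $p\in\Gamma$.
\end{lemma}

\begin{proof}
Let $\cK$ be the Koszul complex of $g_1,\ldots,g_N$ on $\PP$, placed in degrees
$-N,\ldots,0$. Its cohomology is supported on $Z$, in which $\Gamma$ is open and
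closed. Hence $\cK\cong\mathcal A\oplus\cK'$ in the derived category, where
$\mathcal A=\bigoplus_{p\in\Gamma}\cO_{Z,p}$ and $\cK'$ is supported on
$Z\setminus\Gamma$. In particular, $\HH^0(\cK(r))\to H^0(\cO_\Gamma(r))$ is
surjective. Choose a functional $\lambda\neq0$ on $H^0(\cO_\Gamma(r))$ that
vanishes on the image of $S_r$. It induces a functional $\eta\neq0$ on
$\HH^0(\cK(r))$.

The functor $R\mathcal Hom(-,\omega_\PP[N])$ takes the map
$\cK(r)\to\cO_\Gamma(r)$ to a map $\mathcal E\to\cK(u)$, where $\mathcal E$ is an
$\cO_\Gamma$-module. By Serre duality $\lambda\in H^0(\mathcal E)$, and $\eta$ is
its image in $\HH^0(\cK(u))$. Since $\mathcal E$ and $\cK'$ have disjoint
supports, $\eta$ is a nonzero section of $\mathcal A(u)$ annihilated by
$\cI_\Gamma$.

Line bundles on $\PP$ have no intermediate cohomology, so there is an exact
sequence
\[
S_u\longrightarrow\HH^0(\cK(u))\longrightarrow H^N(\omega_\PP(-r))=(S_r)^* .
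\]
The second map is dual to $S_r\to\HH^0(\cK(r))$ and therefore sends $\eta$ to
zero. Thus $\eta$ is the image of a form $h\in S_u$. The class of $h$ in
$\cO_Z(u)$ is $\eta$ along $\Gamma$ and zero elsewhere, as required.
\end{proof}

\begin{lemma}\label{hilbert}
Let $V$ be a variety of codimension $s\geq1$ and dimension $m=N-s$.
\begin{itemize}
\item[(a)] $H_V(j)\leq(j+1)^m\deg V$ for $j\geq0$.
\item[(b)] If $V$ is a component of the zero set of $s$ forms of degrees at most
$t$, then $H_V(j)\geq\binom{j-st+m}{m}\deg V$ for $j\geq st$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Chardin's bound $H_V(j)\leq\binom{j+m}{m}\deg V$ \cite{Ch}.
Part (b) is essentially in \cite{CP}. To prove it let $y_0,\ldots,y_m$ be general
linear forms. They define a finite map $V\to\PP^m$ that is \'etale over
$(1:0:\dots:0)$. The fiber over this point consists of isolated zeros of $s$ forms
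in $\PP^s$. By Lemma~\ref{duality} there are $\deg V$ forms of degree $st$ that
restrict to a basis of the functions on this fiber. They give a local basis of
the direct image of $\cO_V$, and so their images in $S/I_V$ are linearly
independent over $K[y_0,\ldots,y_m]$.
\end{proof}

Next we compare the two sequences introduced in \ref{local}.

\begin{lemma}\label{compare}
Let $V$ be a variety of codimension $s\geq1$.
\begin{itemize}
\item[(a)] If $V$ is a component of the zero set of a collection of forms of
degree $t$, then $\delta_s(V)\leq Nt$.
\item[(b)] $\delta_i(V)\leq N^{2N}\ve_i(V)$ for every $i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $\mathfrak a$ be the ideal sheaf generated by the forms, and let
$\gamma\leq N$ be its log canonical threshold at the generic point of $V$.
Consider the multiplier ideal $\mathcal J=\mathcal J(\mathfrak a^\gamma)$. Over
$\cO_{\PP,V}$ the divisor defining $\mathcal J$ on a log resolution has
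coefficients $\geq-1$. The value $-1$ occurs, and only for components lying over
the closed point. Hence $\mathcal J\cO_{\PP,V}=\mathfrak n$, and in particular
$\mathcal J\subset\cI_V$. Nadel's vanishing theorem \cite[Section 9.4]{La2} gives
$H^j(\mathcal J(l))=0$ for $j>0$ and $l+N+1>\gamma t$. Thus $\mathcal J$ is
$Nt$-regular, and $\mathcal J(Nt)$ is globally generated.

(b) Write $Z_t$ for the zero set of $[I_V]_t$. Suppose that $Z_t$ has codimension
$\rho\geq i$ at the generic point of $V$. We claim that either
$\delta_\rho(V)\leq Nt$, or $Z_{N^2t}$ has codimension greater than $\rho$ there.
Indeed, assume that $\delta_\rho(V)>Nt$, and let $W\supset V$ be any component of
$Z_t$ of codimension $\rho$. By (a) there are $\rho$ forms of degree $Nt$ in $I_W$
with a maximal Jacobian minor not in $I_W$. This minor has degree at most $N^2t$,
and it lies in $I_V$ because $\delta_\rho(V)>Nt$. So $W\not\subset Z_{N^2t}$,
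which proves the claim. Now start with $t=\ve_i(V)$. The second alternative can
occur at most $N-1$ times in a row, and (b) follows.
\end{proof}

We can now prove the converse of B\'ezout's inequality. Results of this kind are
due to Chardin and Philippon \cite{CP} and Walsh \cite{W}. We give a proof because
we need transversal equations, and varieties that are not geometrically
irreducible.

\begin{proposition}\label{bezout}
There is a constant $C_0$ depending only on $N$ such that every variety $V$ of
codimension $s\geq 1$ satisfies $\delta_1(V)\cdots\delta_s(V)\leq C_0\deg V$.
\end{proposition}

\begin{proof}
We use induction on $s$. Write $\delta_j=\delta_j(V)$ and $G=2N^{2N+1}$. Let $i$
be the largest index with $1\leq i<s$ and $\delta_{i+1}>G\delta_i$, or $i=0$ if
there is none. Set $t=\ve_{i+1}(V)-1$. By Lemma~\ref{compare}(b),
\begin{equation}\label{block}
\delta_j\leq G^NN^{2N}(t+1)\quad\text{for } j>i,
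\qquad\text{and}\qquad t\geq2N\delta_i\quad\text{if } i>0 .
\end{equation}
Choose forms $g_1,\ldots,g_i\in I_V$ of degrees $\delta_1,\ldots,\delta_i$ that are
independent in $\mathfrak n/\mathfrak n^2$. Their zero set has a unique component
$W$ containing $V$, and $W$ has codimension $i$. If $i=0$ then $W=\PP$.

The zero set of $[I_V]_t$ lies in that of $g_1,\ldots,g_i$, and it has codimension
at most $i$ at $V$. Hence it contains $W$. Therefore $I_V$ and $I_W$ agree in all
degrees $\leq t$. Lemma~\ref{hilbert} and (\ref{block}) now give
\[
\frac{(t+1)^{N-i}}{2^NN!}\deg W\leq H_W(t)=H_V(t)\leq(t+1)^{N-s}\deg V ,
\]
where the first inequality is obvious for $i=0$. So
$\delta_{i+1}\cdots\delta_s\deg W$ is at most a constant times $\deg V$.

By the induction hypothesis for $W$, it remains to show that
$\delta_j\leq\delta_j(W)$ for $1\leq j\leq i$. The forms $g_1,\ldots,g_i$ show that
$\delta_j(W)\leq\delta_i$. Choose $j$ forms of degree $\delta_j(W)$ in $I_W$ with
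a maximal Jacobian minor not in $I_W$. This minor has degree at most
$N\delta_i\leq t$, so it is not in $I_V$ either. Hence $\delta_j\leq\delta_j(W)$.
\end{proof}

\section{The core of points on a complete intersection}

In this section we prove the structure theorem for Galois orbits.

\begin{AD}\label{orbit}
Keep the notation of \ref{local}. Let $f_1,\ldots,f_c\in S$ be nonzero forms of
degrees $d_1\leq\dots\leq d_c$, where $1\leq c<N$, and let $X$ be their zero
scheme. Set $n=N-c$, $D=\prod d_i$, and $r=\sum d_i-N-1$. Let $\Gamma$ be a closed
point of $X$ of degree $e$ such that
\begin{equation}\label{dependent}
H_\Gamma(r)<e .
\end{equation}
The ring $R=S/I_\Gamma$ is a one-dimensional domain, so
$\core(\m)=\m^{a(R)+2}$ by \cite[4.4]{FPU}, where $a(R)$ is the $a$-invariant.
Thus (\ref{dependent}) says that $\core(\m)\subset\m^{r+2}$. Equivalently, the $e$
geometric points of $\Gamma$ satisfy $\CB(r)$.
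\end{AD}

The following lemma converts the form provided by Lemma~\ref{duality} into a
lower bound for $e$.

\begin{lemma}\label{deform}
In the setting of $\ref{orbit}$ let $V$ be a variety of dimension $c$, and let
$h\notin I_V$ be a form of degree $u<d_1$ such that
$h\,\cI_\Gamma\cO_V\subset(f_1,\ldots,f_c)\cO_V$. Then
\[
e\geq\deg V\cdot\prod_{i=1}^c(d_i-u).
\]
\end{lemma}

\begin{proof}
Choose general forms $q_i$ of degrees $d_i-u$. They cut $V$ transversally in
$e'=\deg V\prod(d_i-u)$ geometric points, at which $V$ is smooth and $h\neq0$.
Let $\mathcal Z^\circ$ be the subscheme of $\{h\neq0\}\times\PP^1\subset V\times\PP^1$
defined by
\[
\mu f_i=\lambda hq_i\qquad(1\leq i\leq c),
\]
and let $\mathcal Z$ be its scheme-theoretic closure in $V\times\PP^1$. The map
$\mathcal Z\to\PP^1$ is \'etale at $e'$ geometric points over $\mu=0$. Hence its
generic fiber has at least $e'$ geometric points.

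Now set $\mu=1$ and work on an affine open subset of $V$. For a section $z$ of
$\cI_\Gamma\cO_V$ we can write $hz=\sum a_if_i$. The equation
$z=\lambda\sum a_iq_i$ holds on $\mathcal Z^\circ$, hence on $\mathcal Z$. Thus the
fiber of $\mathcal Z$ over $\lambda=0$ is a subscheme of $\Gamma$. Since
$\mathcal Z$ is proper, it is finite over a neighborhood of $\lambda=0$, and its
generic fiber has length at most $e$. Therefore $e'\leq e$.
\end{proof}

\begin{theorem}\label{main}
For all positive integers $N$ and $B$ there are constants $C$ and $d_0$ with the
following property. In the setting of $\ref{orbit}$ suppose that $d_1\geq d_0$ and
$e\leq BD$. Then one of these statements holds:
\begin{itemize}
\item[(a)] $\Gamma$ lies on a variety $T\subset X$ with $\dim T>0$ and
$\deg T\leq Ce/d_1$;
\item[(b)] $\Gamma$ is an isolated point of $V\cap X$ for a variety $V$ with
$\dim V=c$ and $\deg V\leq B$.
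\end{itemize}
If $B=1$ and {\rm (b)} holds, then $V$ is a linear space, $e\geq\prod(d_i-n)$, and
there is a form $h\notin I_V$ of degree $n$ with
$h\,\cI_\Gamma\cO_V\subset(f_1,\ldots,f_c)\cO_V$.
\end{theorem}

\begin{proof}
Set $C=N^NC_0$, and write $\ve_j=\ve_j(\Gamma)$ and $\delta_j=\delta_j(\Gamma)$.
Applying Lemma~\ref{duality} to forms of degrees $\ve_1,\ldots,\ve_N$ that are a
regular sequence at $\Gamma$, we obtain
\[
\ve_1+\dots+\ve_N\geq d_1+\dots+d_c .
\]
Let $i$ be the largest index with $\ve_{n+i}>d_i$, or $i=0$ if there is none. For
$j>i$ we subtract the inequalities $\ve_{n+l}\leq d_l$ with $l>j$, and find that
$\ve_1+\dots+\ve_{n+j}\geq d_j$. Hence
\begin{equation}\label{large}
d_j\leq N\ve_{n+j}\qquad\text{for } j>i .
\end{equation}

First suppose that $i>0$. The zero set of $[I_\Gamma]_{d_i}$ has codimension
$\rho<n+i$ at $\Gamma$. Let $W\supset\Gamma$ be a component of codimension $\rho$.
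Then $W$ is also a component of the zero set of $\rho$ forms of degrees
$\ve_1,\ldots,\ve_\rho$, so $\deg W\leq\ve_1\cdots\ve_{n+i-1}$. The forms
$f_1,\ldots,f_i$ vanish on $W$. Thus a component $T$ of $W\cap X$ through $\Gamma$
has dimension at least $N-\rho-(c-i)>0$. By (\ref{large}) and
Proposition~\ref{bezout},
\[
\deg T\leq\ve_1\cdots\ve_{n+i-1}\,d_{i+1}\cdots d_c
\leq N^N\,\frac{\ve_1\cdots\ve_N}{\ve_{n+i}}\leq\frac{Ce}{d_1}.
\]
So (a) holds.

Now suppose that $i=0$. From (\ref{large}) and Proposition~\ref{bezout} we obtain
\[
\delta_1\cdots\delta_n\leq Ce/D\leq CB .
\]
Choose forms $g_1,\ldots,g_n\in I_\Gamma$ of degrees $\delta_1,\ldots,\delta_n$ that
are part of a regular system of parameters at $\Gamma$. Near $\Gamma$ they
generate the ideal of a variety $V$ of dimension $c$, and $\deg V\leq Ce/D$. If
$V\cap X$ has a positive-dimensional component $T$ through $\Gamma$, then
$\deg T\leq d_2\cdots d_c\deg V\leq Ce/d_1$, and again (a) holds.

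Otherwise Lemma~\ref{duality} applies to $g_1,\ldots,g_n,f_1,\ldots,f_c$. It yields
a form $h$ of degree $u=\delta_1+\dots+\delta_n\leq NCB$ such that
$h\,\cI_\Gamma\cO_V\subset(f_1,\ldots,f_c)\cO_V$. Moreover
$h\notin(g_1,\ldots,g_n)\cO_{\PP,\Gamma}$, that is, $h\notin I_V$. If $d_0$ is large
enough, Lemma~\ref{deform} gives
\[
\deg V\leq B\,(1-NCB/d_1)^{-c}<B+1 ,
\]
which proves (b). For the last assertion we apply Lemmas~\ref{duality} and
\ref{deform} once more, with $g_1,\ldots,g_n$ the linear equations of $V$. Then
$u=n$.
\end{proof}

Alternative (a) cannot be omitted, since $r+2$ conjugate points on a line in $X$
satisfy (\ref{dependent}).

\section{Pencils on smooth complete intersections}

We now exclude alternative (a) for orbits that move on a smooth complete
intersection.

\begin{AD}\label{ci}
Let $X\subset\PP^N_\CC$ be a smooth complete intersection of dimension $n\geq1$,
defined by forms $f_1,\ldots,f_c$ of degrees $2\leq d_1\leq\dots\leq d_c$. Define
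$D$ and $r$ as in \ref{orbit}, so that $\omega_X=\cO_X(r)$. Let $K_0$ be a finitely
generated extension field of $\CC$. We call a variety $T\subset X_{K_0}$ {\it
moving} if the projection $T\to X$ is dominant.

A {\it pencil} consists of a moving curve $T\subset X_{K_0}$ and an element $t$ of
its function field $L$ that is transcendental over $K_0$. Set $K=K_0(t)$. The {\it
degree} of the pencil is $e=[L:K]$. As $L$ is generated by $K_0$ and $\CC(X)$, it is
the residue field of a closed point $\Gamma\subset X_K$ of degree $e$, which we
call the {\it generic fiber}. Every variety in $X_K$ that contains $\Gamma$ is
moving.

A covering family of curves of gonality $e$ gives rise to a pencil of degree $e$.
So does a dominant map $X\dashrightarrow\PP^n$ of degree $e$: one takes
$L=\CC(X)$, $K=\CC(t_1,\ldots,t_n)$, and $K_0=\CC(t_1,\ldots,t_{n-1})$.
\end{AD}

The next lemma is the trace argument of \cite{BCD, BDELU}, in the form we need.

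\begin{lemma}\label{trace}
The generic fiber $\Gamma$ of a pencil of degree $e$ satisfies $H_\Gamma(r)<e$.
\end{lemma}

\begin{proof}
The $L$-vector space $\Der_\CC(L)$ is spanned by $\partial_1=\partial/\partial t$
and by the derivations of $K_0$, extended so as to kill $t$. It maps onto
$\Der_\CC(\CC(X),L)$, and $\partial_1$ has nonzero image because $K_0$ and $\CC(X)$
generate $L$. Hence there are derivations $\partial_2,\ldots,\partial_n$ of $K_0$
such that $\partial_1,\ldots,\partial_n$ map to a basis. Let $\omega_0$ be a
rational $n$-form on $X$ such that $(F/x_0^r)\,\omega_0$ is regular for every form
$F$ of degree $r$. Then $w=\omega_0(\partial_1,\ldots,\partial_n)$ is a nonzero
element of $L$.

Let $Y$ be a smooth projective model of $K_0$. Pull a regular $n$-form on $X$ back
to a smooth projective model of $L$, and take its trace to $K$. The result is a
regular $n$-form on $Y\times\PP^1$. Such a form comes from $Y$, so its contraction
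with $\partial_1$ vanishes. Therefore ${\rm Tr}_{L/K}(wF/x_0^r)=0$ for all complex
forms $F$ of degree $r$, and by linearity for all forms over $K$. Since the trace
pairing is nondegenerate, the elements $F/x_0^r$ do not fill $L$.
\end{proof}

\begin{theorem}\label{smooth}
In the setting of $\ref{ci}$ let $B$ be a positive integer, and suppose that $d_1$
is sufficiently large in terms of $N$ and $B$. Then the generic fiber of every
pencil of degree at most $BD$ satisfies Theorem~$\ref{main}${\rm (b)}. In
particular, the generic fiber of a pencil of degree at most $D$ lies in a
$c$-plane, and
\[
\irr(X)\geq\cg(X)\geq\prod_{i=1}^c(d_i-n).
\]
\end{theorem}

\begin{proof}
Let $\nu\leq D$ be the least degree of a positive-dimensional moving variety $T$,
over all fields $K_0$. Cutting by generic hyperplanes we may assume that $T$ is a
curve. Adjoin indeterminates $u_1,\ldots,u_N$ to $K_0$ and set
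$t=\sum u_ix_i/x_0$. This defines a pencil of degree $\nu$, whose generic fiber is
the generic hyperplane section of $T$. By Lemma~\ref{trace} we may apply
Theorem~\ref{main} to it, with $B=1$. For $d_1>C$, alternative (a) contradicts the
minimality of $\nu$. Hence $\nu\geq\prod(d_i-n)\geq D/2$.

Now consider any pencil of degree at most $BD$. Alternative (a) would give a
positive-dimensional moving variety of degree at most $CBD/d_1<D/2$. So (b) holds.
The remaining claims follow from the case $B=1$.
\end{proof}

\section{The degree of irrationality}

It remains to study the residual scheme of a fiber in its $c$-plane. We begin by
bounding its size when $X$ is general. Part (a) below is a version of Tougeron's
theorem that map germs are finite in general \cite{T}.

\begin{lemma}\label{general}
There are integers $\ell$ and $q_0$, depending only on $n$ and $c$, such that if
$d_1\geq\max\{\ell,q_0\}$ and $f_1,\ldots,f_c$ are general, then every $c$-plane
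$\Lambda$ has the following properties:
\begin{itemize}
\item[(a)] $\Lambda\cap X$ is finite and has length less than $\ell$ at each point;
\item[(b)] a hypersurface of degree $n$ in $\Lambda$ contains at most $q_0$ points
of $X$.
\end{itemize}
The same then holds over every algebraically closed extension field of $\CC$.
\end{lemma}

\begin{proof}
(a) Let $\mathfrak q$ be the maximal ideal of $P=\CC[[y_1,\ldots,y_c]]$. An ideal
$I$ has colength at least $j$ if and only if $I+\mathfrak q^j$ does. Hence the
$c$-tuples generating an ideal of colength at least $j$ are the preimage of a
closed subset $A_j$ of $(P/\mathfrak q^{j+1})^c$. Represent a point of $A_j$ by
polynomials $\phi_i$ of degree at most $j$. The polynomials $\phi_i+y_i^{j+1}$
generate an ideal of colength less than $j'=(j+1)^c+1$. So $A_{j'}$ lies in the
preimage of $A_j$ and contains none of its irreducible components. Thus the
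codimension of $A_j$ tends to infinity. Choose $\ell$ so that the codimension of
$A_\ell$ exceeds the dimension of the variety of pairs $p\in\Lambda$. Since forms
of degree at least $\ell$ have arbitrary $\ell$-jets at $p$, a dimension count
proves (a).

(b) Let $q_0$ be the dimension of the variety of pairs consisting of a $c$-plane
and a hypersurface of degree $n$ in it. On such a hypersurface, $q=q_0+1$ distinct
points depend on at most $q(c-1)$ parameters, and they impose $qc$ conditions on
$f_1,\ldots,f_c$. As $q_0+q(c-1)<qc$, this proves (b).

Both statements assert that certain schemes of finite type are empty, so they
are preserved by field extensions.
\end{proof}

\begin{corollary}\label{covgon}
Let $X$ be general and $d_1$ sufficiently large in terms of $N$. Let $\Gamma$ be
the generic fiber of a pencil of degree $e\leq D$, and let $\Lambda$ be the
$c$-plane of Theorem~$\ref{smooth}$. Then $\Lambda\cap X_K$ is the disjoint union
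of $\Gamma$ and a scheme of length $D-e$ with at most $q_0$ geometric points. In
particular,
\[
D-q_0\ell\leq\cg(X)\leq\irr(X)\leq D .
\]
\end{corollary}

\begin{proof}
The scheme $\Lambda\cap X_K$ is finite of length $D$. Let $h$ be the form of degree
$n$ from Theorem~\ref{main}. It vanishes at every point of $\Lambda\cap X_K$ other
than $\Gamma$. It does not vanish at $\Gamma$, because $e\geq\prod(d_i-n)>q_0$.
Hence $\Lambda\cap X_K$ is reduced at $\Gamma$, and Lemma~\ref{general} gives the
rest.
\end{proof}

\begin{AD}\label{verygeneral}
Keep the assumptions of \ref{ci}, and let $d_1$ be sufficiently large in terms of
$N$. Suppose that $X$ is {\it very general}, by which we mean that the
coefficients of $f_1,\ldots,f_c$ are algebraically independent over $\QQ$. Any two
such $X$ of the same multidegree are conjugate under ${\rm Aut}(\CC)$, so they
have the same degree of irrationality, and they satisfy Lemma~\ref{general}. By
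\cite[Proposition 3.8]{BDELU}, which rests on work of Ein and Voisin, the
normalization of any irreducible curve on a very general hypersurface of degree
$d$ in $\PP^N$ has gonality at least $d-2N$. We may therefore assume that every
curve on $X$ has gonality greater than $q_0$.

Let $(\Lambda_b)_{b\in Y}$ be a family of $c$-planes over a smooth projective
rational variety $Y$ of dimension $n$. Write $\mathcal P\to Y$ for its total space
and $\pi:\mathcal P\to\PP^N$ for the natural map. The scheme $\pi^{-1}(X)$ is
defined by $c$ equations and is finite over $Y$, hence flat of degree $D$. The
projection formula gives the equality of cycles
\begin{equation}\label{order}
\pi_*[\pi^{-1}(X)]=\deg\pi\cdot[X].
\end{equation}
We call the family a {\it congruence of order one} if $\pi$ is birational. In this
case one component of $\pi^{-1}(X)$ maps birationally onto $X$, and so the family
induces a dominant map $X\dashrightarrow Y$. Suppose in addition that
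$p_1,\ldots,p_q$ are points of $X$ at which the general $\Lambda_b$ meets $X$ with
lengths $\mu_1,\ldots,\mu_q$. Then $Y\times\{p_i\}$ is another component, of
multiplicity $\mu_i$, and therefore
\begin{equation}\label{upper}
\irr(X)\leq D-\textstyle\sum\mu_i .
\end{equation}
\end{AD}

Every map of degree at most $D$ arises in this way. For hypersurfaces, the use of
congruences is due to \cite{BCD, BDELU}.

\begin{theorem}\label{cong}
In the setting of $\ref{verygeneral}$, every dominant map
$\varphi:X\dashrightarrow\PP^n$ of degree $e\leq D$ is induced by a congruence of
order one. There are points $p_1,\ldots,p_q\in X$, with $q\leq q_0$, such that a
general member $\Lambda_b$ meets $X$ in a fiber of $\varphi$ and a scheme $Z_b$ of
length $D-e$ with support $\{p_1,\ldots,p_q\}$.
\end{theorem}

\begin{proof}
Let $K=\CC(\PP^n)$, and let $\Gamma\subset\Lambda$ be as in
Corollary~\ref{covgon}. Let $\Gamma'\neq\Gamma$ be a closed point of
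$\Lambda\cap X_K$. Its residue field is the function field of a cover
$Y'\to\PP^n$ of degree at most $q_0$, which comes with a rational map
$Y'\dashrightarrow X$. If this map were not constant, it would be nonconstant on
some component of the preimage of a general line. The image of that component
would be a curve on $X$ of gonality at most $q_0$, which is impossible. Hence
$\Gamma'$ comes from a point of $X(\CC)$.

The plane $\Lambda$ defines a rational map from $\PP^n$ to the Grassmannian.
Resolving it we obtain a family $(\Lambda_b)_{b\in Y}$. We have shown that
$\pi^{-1}(X)$ consists of the closure of $\Gamma$, which has multiplicity one and
maps birationally onto $X$, and of components $Y\times\{p_i\}$. So $\deg\pi=1$ by
(\ref{order}).
\end{proof}

The number $D-e$ thus depends only on the congruence and on finitely many jets of
$X$. Thom's transversality argument allows us to transfer these data from one
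multidegree to another.

\begin{theorem}\label{constant}
For all $n,c\geq1$ there are integers $d_0$ and $m(n,c)$ such that a very general
complete intersection $X\subset\PP^{n+c}_\CC$ of degrees $d_1,\ldots,d_c\geq d_0$
has
\[
\irr(X)=d_1\cdots d_c-m(n,c).
\]
\end{theorem}

\begin{proof}
For a large multidegree $\mathbf d$ write $m(\mathbf d)=D-\irr(X)\geq0$. It suffices
to show that $m(\mathbf d')\geq m(\mathbf d)$ for any two large multidegrees, and we
may assume that $m(\mathbf d)>0$. Apply Theorem~\ref{cong} to a map of least degree
on $X$. We obtain a congruence of order one whose general member meets $X$ at
$p=(p_1,\ldots,p_q)$ with lengths $\mu_i<\ell$, where $\sum\mu_i=m(\mathbf d)$. After
a change of coordinates over $\QQ$, the points $p_i$ lie in the chart
$\mathbb A^N=\{x_0\neq0\}$.

Let $F_{\mathbf d}$ be the space of $c$-tuples of polynomials on $\mathbb A^N$ of
degrees at most $d_1,\ldots,d_c$, and $U$ the space of $q$-tuples of distinct
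points in $\mathbb A^N$. Let $J\to U$ be the bundle whose fibers consist of the
$\ell$-jets, at these $q$ points, of maps $\mathbb A^N\to\mathbb A^c$. All these
spaces are defined over $\QQ$, and $J$ does not depend on $\mathbf d$. We may assume
that all degrees are at least $q_0(\ell+2)$, so that even the $(\ell+1)$-jets at
$q$ points can be prescribed arbitrarily. In particular, the evaluation map
$j_{\mathbf d}:U\times F_{\mathbf d}\to J$ is a surjection of vector bundles over
$U$, and likewise for $\mathbf d'$.

Set $\sigma=j_{\mathbf d}(p,f)$, where $f=(f_1,\ldots,f_c)$. Let $\Sigma$ be the
smooth locus of the Zariski closure of $\sigma$ over $\QQ$. Since $f$ is generic
over $\QQ$, the projection $j_{\mathbf d}^{-1}(\Sigma)\to F_{\mathbf d}$ is smooth at
$(p,f)$. Equivalently, the map $j_{\mathbf d}(-,f):U\to J$ is transversal to
$\Sigma$ at $p$. This condition involves only the $(\ell+1)$-jets of $f$ at the
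points $p_i$. Choose $f'\in F_{\mathbf d'}$ with the same $(\ell+1)$-jets. Then
$j_{\mathbf d'}^{-1}(\Sigma)\to F_{\mathbf d'}$ is smooth at $(p,f')$, hence
dominant.

The variety $j_{\mathbf d'}^{-1}(\Sigma)$ is an affine bundle over $\Sigma$ and so is
irreducible over $\QQ$. Let $(p'',f'')$ be a complex point of it that is generic
over $\QQ$. Then $f''$ defines a very general complete intersection $X''$ of
multidegree $\mathbf d'$. Moreover $j_{\mathbf d'}(p'',f'')$ is generic in $\Sigma$,
so it equals $\tau(\sigma)$ for some $\tau\in{\rm Aut}(\CC)$. Apply $\tau$ to our
congruence. Lengths less than $\ell$ are determined by $\ell$-jets, so the general
member of the new congruence meets $X''$ at $p_i''$ with length $\mu_i$. Now
(\ref{upper}) gives $m(\mathbf d')\geq m(\mathbf d)$.
\end{proof}

One has $m(n,1)=1$ by \cite{BDELU}. We finish by computing the constant for
surfaces and in codimensions two and three. The case $n=1$ agrees with
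\cite{HLU}.

\begin{theorem}\label{value}
If $c\geq2$, then $m(n,c)\geq c(n+1)$. Equality holds if $n\leq2$ or $c\leq3$. In
these cases every map $X\dashrightarrow\PP^n$ of least degree is, up to a
birational automorphism of $\PP^n$, the projection from a $(c-1)$-plane.
\end{theorem}

\begin{proof}
Set $q=c(n+1)$. Consider the variety of tuples $(\Pi,p_1,\ldots,p_q,f)$, where
$\Pi$ is a $(c-1)$-plane, the $p_i$ are distinct points of $\Pi$, and $f(p_i)=0$.
It is irreducible of dimension
\[
c(n+1)+q(c-1)+\dim F_{\mathbf d}-qc=\dim F_{\mathbf d}.
\]
We claim that it dominates $F_{\mathbf d}$. It suffices to find one point where the
projection is unramified. Fix $\Pi=\PP(E)$ with $E\subset\CC^{N+1}$. As $c\geq2$,
there are distinct points $p_i\in\Pi$ and linear forms $\xi_i\in E^\perp$ such that
the tensors $p_i\otimes\xi_i$ form a basis of $E\otimes E^\perp$. Choose $f$ whose
zero scheme is smooth of dimension $n$ at each $p_i$, with a tangent space $T_i$
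that lies in $\{\xi_i=0\}$ and meets $\Pi$ only in $p_i$. A tangent vector with $f$
fixed gives a map $\psi:E\to\CC^{N+1}/E$ such that $\xi_i(\psi(p_i))=0$ for all
$i$. Hence $\psi=0$, and then the points $p_i$ do not move either. This proves the
claim. The $c$-planes through $\Pi$ form a congruence of order one, so
$m(n,c)\geq c(n+1)$ by (\ref{upper}).

Now assume that $n\leq2$ or $c\leq3$, and write $m=m(n,c)$. Apply
Theorem~\ref{cong} to a map of least degree. Let $p_1,\ldots,p_q$ now denote the
resulting points, $\mu_i$ the length of $Z_b$ at $p_i$, and $\Pi$ the span of the
points. Set $s=\dim\Pi$. Since the planes $\Lambda_b$ contain $\Pi$ and sweep out
$\PP^N$, we have $s\leq c-1$, and the general $\Lambda_b$ is not contained in the
tangent space of $X$ at any $p_i$. So $Z_b$ has embedding dimension at most
$\min\{n,c-1\}\leq2$ at each point.

The subschemes of $\mathbb A^c$ that are supported at the origin and have length
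$\mu$ and embedding dimension at most two form a family of dimension at most
$(c-1)(\mu-1)$. Indeed, some coordinate projection embeds such a scheme in
$\mathbb A^2$. Its image varies in a family of dimension $\mu-1$ by Brian\c con's
theorem \cite{Br}, and each of the other $c-2$ coordinates is an element of its
maximal ideal.

We count the tuples $(\Pi,p_1,\ldots,p_q,\Lambda,Z)$ of the same numerical type
with $Z\subset\Lambda\cap X$. Since $m\leq q_0\ell\leq d_1$, the scheme $Z$ imposes
$cm$ independent conditions on $f$. So for very general $X$ these tuples form a
family of dimension at most
\begin{align*}
&(s+1)(N-s)+qs+n(c-s)+(c-1)(m-q)-cm\\
&\qquad=n(c+1)+(s+1)(c-s)-q(c-1-s)-m\\
&\qquad\leq n(c+1)+s+1-m ,
\end{align*}
where the last step uses $q\geq s+1$. On the other hand, the planes $\Lambda_b$
vary in a family of dimension $n$. Therefore
\[
m\leq nc+s+1\leq c(n+1).
\]
By the first part of the proof both inequalities are equalities. Thus $s=c-1$,
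and the congruence consists of the $c$-planes through $\Pi$.
\end{proof}

\begin{remark}\label{osc}
Suppose that $c\geq\binom{n+j}{n}$. Then some $(c-1)$-plane $\Pi$ contains the
$j$-th infinitesimal neighborhood in $X$ of a point $p$. A $c$-plane through $\Pi$
is defined by $n$ linear forms that vanish on $X$ to order at least $j+1$ at $p$.
By (\ref{upper}) we obtain $m(n,c)\geq(j+1)^n$. For instance, $m(6,7)\geq64$,
whereas $c(n+1)=49$. Letting $j$ grow gives
$\liminf_{c\to\infty}m(n,c)/c\geq n!$, which exceeds $n+1$ as soon as $n\geq3$.
\end{remark}

\end{document}
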